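# The threshold bias of the triangle game is $(1+o(1))\sqrt{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the triangle game, Maker and Breaker alternately claim $1$ and $b$ edges of $K_n$, and Maker wins if she builds a triangle. We prove that Breaker wins with $b=(1+o(1))\sqrt{2n}$. This matches the 1978 lower bound of Chvátal and Erdős and determines the threshold bias asymptotically. The best previous upper bound was $(1+o(1))\sqrt{8n/3}$. The result also confirms the sharp-threshold conjecture of Bednarska and Łuczak for the first time for a graph containing a cycle.

## 1. Introduction

In a $(1:b)$ Maker–Breaker game on $K_n$, each round consists of Maker claiming one free edge and Breaker then claiming $b$ free edges. The *threshold bias* is the least $b$ for which Breaker wins.

If the turns are decided by coin tosses instead, Maker's winning probability is the probability that a random graph has her target property. The reason, found by Peres, Schramm, Sheffield and Wilson [13], is that either player can imitate the other. Ferber, Krivelevich and Kronenberg [6] compare these random-turn games with the classical biased ones. For connectivity [8] and Hamiltonicity [11], the random graph correctly predicts the threshold bias $(1+o(1))n/\ln n$. Their example of a game where this prediction fails is the *triangle game*, whose asymptotic threshold bias $b_\triangle(n)$ has remained unknown.

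**Previous results.** Chvátal and Erdős [4] introduced the triangle game in 1978 and proved
$$\sqrt{2n}-O(1)\le b_\triangle(n)\le \lceil 2\sqrt n\,\rceil .$$
Balogh and Samotij [1] lowered the upper bound to $(2-\frac1{24})\sqrt n$ and gave evidence that $\sqrt2$ is the correct constant. The best bound to date, $(1+o(1))\sqrt{8n/3}$, is due to Glazik and Srivastav [9]. Recently Lüderssen, Nießen and Rathke [12] obtained the constant $\sqrt2$ in modified games where Breaker may save moves for later rounds. They left the original problem open.

Bednarska and Łuczak [3] found the order of the threshold bias for building any fixed graph $H$, and conjectured that a leading constant always exists. This was open for every $H$ containing a cycle (see [9, 14]).

**Theorem 1.** *For every $\gamma>0$ and all sufficiently large $n$, Breaker wins the $(1:b)$ triangle game on $K_n$ whenever $b\ge(1+\gamma)\sqrt{2n}$. Consequently*
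$$b_\triangle(n)=(1+o(1))\sqrt{2n}.$$

For completeness we recall the lower bound of [4]. Maker claims edges at one vertex and completes a triangle as soon as she can. Suppose that Breaker wins and that this vertex runs out of free edges in round $j$. At the end of that round he owns the other $n-1-j$ edges at the vertex and all $\binom j2$ edges between Maker's leaves. Hence
$$jb\ge \binom j2+n-1-j, \tag{1}$$
which gives $b\ge\sqrt{2n-2}-\frac32$.

**Outline.** The strategies of [4] and [9] keep all Maker degrees below about $b/2$. By (1), this is impossible for biases asymptotically below $\sqrt{8n/3}$. We therefore allow degrees close to $b$ and control the number of threats that a move actually creates. Counting actual threats is also central in the modified game of [12].

Our first tool is a deterministic substitute for imitation. After blocking the new threats, Breaker spends his spare moves so that their distribution follows that of Maker's edges. Then a vertex can have many Maker neighbours in a small set only if those moves left Breaker few spare moves.

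Our second tool limits such forcing moves. At a small extra cost, Breaker makes the neighbourhoods of the neighbours of each vertex overlap at least as much as random sets would. Many would-be threats are then already blocked. An extremal argument in Section 5 combines the two facts.

The weight functions we use go back to Erdős and Selfridge [5] and Beck [2]. Lemma 2 extends an idea of [9], where Breaker chooses edges that serve two dangerous vertices at once. Lemma 5 is an energy-increment argument of the kind used for weak and sparse regularity [7, 10]. The proof is self-contained.

**Conventions.** Extra edges never harm Breaker, so we let him claim fewer than $b$ edges in a turn. A win for Breaker on $K_n$ gives a win on every smaller complete graph.

Fix $\varepsilon\le 1/10$ with $1/\varepsilon$ a positive integer, and put
$$\delta=\varepsilon^2/100,\qquad k=1/\delta,\qquad K=k^7 .$$
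Let $q$ be a sufficiently large multiple of $2k^K$, let $n=q^2/2$, and let $V=V(K_n)$. For Theorem 1 it suffices to show that **Breaker wins with bias $(1+6\varepsilon)q$.** Implied constants depend only on $\varepsilon$. We write $x^+=\max(x,0)$. The phrase "between rounds" includes the start of the game.

## 2. Two potential lemmas

Both lemmas remain valid if Breaker also claims other edges during his turns.

A *test* is a function $A:E(K_n)\to[0,1]$. Breaker may *open* tests between rounds, depending on the play so far. Each test has an initial weight $\pi_A>0$, and the initial weights of all tests ever opened sum to at most $1$.

**Lemma 2 (copying).** *Suppose that in round $t$ Maker claims $e_t$, and Breaker is then given an integer $r_t\in[0,2q]$. He can claim $r_t$ edges in that round (or all free edges, if fewer remain), called copy edges, so that after every round each open test satisfies*
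$$\sum_{\text{copy edges }e}A(e)\ \ge\ (1-3\delta)\sum_t r_tA(e_t)-\frac{2q}{\delta}\ln\frac2{\pi_A}.$$
*Both sums cover the rounds since $A$ was opened.*

*Proof.* Put $\lambda=\delta/(2q)$ and $\mu=\lambda/(1-\delta)$. In round $t$, multiply the weight of each open test $A$ by $1+\lambda r_tA(e_t)$. For each copy edge $e$, multiply it by $1-\mu A(e)$. The *load* of an edge $e$ is the sum, over open tests, of $A(e)$ times the current weight of $A$. Breaker always chooses a free edge of maximum load.

Let $G_t$ be the maximum load of a free edge just before Maker's move in round $t$. Let $G_t'$ be this maximum at the end of the round, or $0$ if no edge is free. Set $G_0'=0$. During round $t$ the total weight grows by at most $\lambda r_tG_t-\mu r_tG_t'$.

We show that the maximum load cannot drop much in total. Sum over the rounds played so far and put $\Sigma=\sum r_tG_t$. The numbers
$$\Delta_t=(1+\lambda r_t)G_t-G_t'$$
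are nonnegative. Also, $G_t-G_{t-1}'$ is at most the initial weight of the tests opened just before round $t$. Telescoping gives $\sum\Delta_t\le\lambda\Sigma+1$. Therefore
$$\sum r_tG_t'\ge\Sigma-2q\sum\Delta_t\ge(1-\delta)\Sigma-2q .$$
So the total weight is at most
$$1+\lambda\Sigma-\mu\big((1-\delta)\Sigma-2q\big)=1+2q\mu\le2 .$$

In particular, $A$ has weight at most $2$. For $0\le x\le\delta$ we have $\ln(1+x)\ge(1-\delta)x$ and $\ln(1-x)\ge -x/(1-\delta)$. Hence
$$(1-\delta)\lambda\sum_t r_tA(e_t)-\frac{\lambda}{(1-\delta)^2}\sum_{\text{copy edges }e}A(e)\le\ln\frac2{\pi_A},$$
and the lemma follows. ∎

A *trap* is a set $D$ of edges that is initially empty and may be redefined immediately after each move of Maker. She *hits* $D$ if she claims an edge that currently belongs to $D$. Let $D^*$ be the set of edges that have belonged to $D$ so far. Traps have initial weights $\pi_D>0$ with sum at most $1$.

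**Lemma 3 (suppression).** *By claiming at most $\varepsilon q$ edges per turn, Breaker can ensure that at all times each trap $D$ has been hit at most*
$$\frac{2|D^*|}{\varepsilon q}+\log_2\frac1{\pi_D}$$
*times.*

*Proof.* Put $a=\varepsilon q$. Double the weight of a trap when Maker hits it. Multiply the weight by $1-1/a$ whenever this procedure claims one of its edges. The load of an edge is the total weight of the traps containing it. In each turn Breaker claims $a$ free edges one at a time, each of maximum load, stopping if none remain.

If Maker's next edge has load $G$, then each of these $a$ edges had load at least $G$. So Breaker lowered the total weight by at least $G$, and Maker raises it by $G$. Her first move hits nothing, so the total weight never exceeds $1$. A trap hit $h$ times therefore satisfies $\pi_D2^h(1-1/a)^{|D^*|}\le1$. Now use $(1-1/a)^a\ge1/4$. ∎

## 3. Breaker's strategy

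### Threats and spare moves

At any moment, let $N(v)$ be the neighbourhood of $v$ in Maker's graph and let $d(v)=|N(v)|$. Unless stated otherwise, "neighbour" refers to Maker's graph. Let $F(v)$ be the set of vertices joined to $v$ by a free edge. Claiming a free edge $uv$ creates
$$T(uv)=|N(u)\cap F(v)|+|N(v)\cap F(u)|$$
*threats*, that is, free edges that would complete a triangle.

For an edge $e$ of Maker, $T(e)$ denotes the value just before she claimed it, and we put
$$\rho(e)=(1+2\varepsilon)q-T(e).$$
Her move is *tame* if $T(e)\le(1+\varepsilon)q$, or equivalently $\rho(e)\ge\varepsilon q$.

For $u\in V$ and $S\subseteq V$, let $c(u,S)$ be the number of copy edges $uz$ with $z\in S$, and let
$$\rho(u,S)=\sum_{w\in N(u)\cap S}\rho(uw).$$
Call $u$ *deficient for $S$* if $c(u,S)<\rho(u,S)-n^{0.9}$.

### Partitions

A partition $\mathcal P$ of $V$ is *admissible* if it has $k^\ell$ parts of equal size for some $0\le\ell<K$. For $Y,F\subseteq V$ define the *excess*
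$$\operatorname{ex}_{\mathcal P}(Y,F)=\sum_{P\in\mathcal P}\Big(|Y\cap F\cap P|-\frac{|Y\cap P|\,|F\cap P|}{|P|}\Big)^+ .$$
As a function of $Y$, the excess is subadditive over disjoint unions and is at most $|Y|$.

An ordered pair $(u,w)$ is *$\mathcal P$-atypical* at a given moment if $uw$ is free and
$$\operatorname{ex}_{\mathcal P}(N(w),F(u))>5\delta q .$$
A neighbour $w$ of $u$ is *$\mathcal P$-flagged* if $(u,w)$ was $\mathcal P$-atypical immediately after the move of Maker that preceded her move $uw$.

List the neighbours of each vertex $w$ in the order in which Maker joined them to $w$. Cut this list into consecutive *blocks* of size $\delta q$, ignoring an incomplete last one. We call $w$ the *owner* of these blocks.

A *splitting* of $\mathcal P$ divides each part $P$ into $k$ equal pieces $P'$. Given a splitting, put
$$\operatorname{disc}(Y)=\sum_{P\in\mathcal P}\ \sum_{\text{pieces }P'\subset P}\Big|\,|Y\cap P'|-\frac{|Y\cap P|}{k}\Big| .$$
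An admissible partition is *regular* at a given moment if, for every splitting, at most $\delta^2n$ of the current blocks $Y$ have $\operatorname{disc}(Y)>\delta^2q$.

### One turn

Each vertex $v$ has a list $L(v)\subseteq V$, initially empty. Breaker answers a tame move $e$ as follows.

1. He claims the $T(e)$ new threats.
2. He claims copy edges by Lemma 2, with $r=\rho(e)+\varepsilon q$.
3. He claims at most $\varepsilon q$ edges by Lemma 3.
4. For each endpoint $v$ of $e$, he claims $\varepsilon q$ free edges from $v$ to $L(v)$, or all of them if there are fewer.

This uses at most $(1+6\varepsilon)q\le 2q$ edges. Step 2 claims at least $2\varepsilon q$ edges unless the board runs out, so there are $O(n^{3/2})$ rounds. It remains to specify the tests, traps and lists.

**Global tests.** For $U,S\subseteq V$ define
$$A_{U,S}(xy)=\tfrac12\big(\mathbf 1[x\in U,\ y\in S]+\mathbf 1[y\in U,\ x\in S]\big).$$
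Breaker opens all these tests at the start, each with weight $5^{-n}$.

**Snapshots.** At the start he takes the *snapshot* $S_0(v)=V$ for every $v$. At the end of the round in which $d(v)$ reaches $j\delta q$, for an integer $j\ge1$, he takes the snapshot $S_j(v)=F(v)$.

On taking $S_j(v)$, he adds to $L(v)$ all vertices currently deficient for $S_j(v)$. He also opens, for every $u$, a new test $A_{\{u\},S_j(v)}$ with weight $n^{-3}$. There are $O(n^{3/2})$ snapshots, so the initial weights of all tests sum to $o(1)$.

**Global traps.** For each $U\subseteq V$ and each admissible $\mathcal P$ there is a trap $D_{U,\mathcal P}$ with weight $n^{-2n}$. Immediately after each move of Maker it is reset to
$$\{uw:\ u\in U,\ (u,w)\text{ is }\mathcal P\text{-atypical}\}.$$

**Epochs.** Divide the game into $O(n^{0.1})$ *epochs* of $\lceil n^{1.4}\rceil$ rounds. At the start of epoch $i$, Breaker chooses a regular partition $\mathcal P_i$. Let $B_i$ be the set of vertices that have more than $\delta q$ $\mathcal P_i$-flagged neighbours at that time. He adds $B_i$ to every list.

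For each $u$ and $i$ there is also a trap $D_{u,i}$ with weight $n^{-2}$. It is empty until Maker has made the first move of epoch $i$, and equals $D_{\{u\},\mathcal P_i}$ for the rest of the game. There are at most $2^nn^n$ global traps, so the initial weights of all traps sum to $o(1)$.

If Breaker can always follow this strategy, Step 1 prevents every triangle. So fix an initial sequence of complete rounds in which Maker's moves were tame and Breaker followed the strategy. We call its end *now*. By induction on the number of rounds, it suffices to prove two things:

- a regular partition exists now;
- every edge that is free now has $T\le(1+\varepsilon)q$.

## 4. What the strategy guarantees

**Lemma 4.** *The following hold between rounds.*

1. *For each $S\subseteq V$, only $O(n^{0.6})$ vertices are deficient for $S$.*
2. *If $u$ was not deficient for a snapshot $S$ when it was taken, then from that time on $\rho(u,S)\le c(u,S)+2n^{0.9}$.*
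3. *Every vertex $v$ has $d(v)<q$, and its snapshots satisfy $|S_j(v)|\le\frac12(q-j\delta q)^2$.*

*Proof.* In Step 2 we have $(1-3\delta)r\ge\rho(e)$. So Lemma 2, applied to a global test, gives
$$\sum_{u\in U}\big(\rho(u,S)-c(u,S)\big)\le\frac{4q}{\delta}\ln(2\cdot5^n)=O(n^{3/2}).$$
Taking $U$ to be the set of deficient vertices proves part 1.

For part 2, apply Lemma 2 to the test $A_{\{u\},S}$ opened with the snapshot. It shows that $\rho(u,S)-c(u,S)$ has since grown by at most $O(q\log n)$.

For part 3, let $d=d(v)$. In the round in which $v$ gained its $j$th neighbour $w$, Step 1 claimed at most $j-1$ edges at $w$. Hence it claimed at least
$$T(vw)-(j-1)=(1+2\varepsilon)q-(j-1)-\rho(vw)$$
edges at $v$. No vertex is deficient at the start, so part 2 gives at least $\rho(v,V)-2n^{0.9}$ copy edges at $v$. Adding these counts, we get
$$|F(v)|\le n-(1+2\varepsilon)qd+\frac{d^2}2+2n^{0.9}=\frac{(q-d)^2}2-2\varepsilon qd+2n^{0.9}.$$
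For $d\ge\delta q$ this is strictly less than $(q-d)^2/2$. That bounds the snapshots with $j\ge1$ and shows that $d$ never reaches $q$. Finally, $|S_0(v)|=q^2/2$. ∎

**Lemma 5.** *Between rounds, a regular partition exists.*

*Proof.* For a partition $\mathcal P$ into at most $k^K$ equal parts, define its energy by
$$\mathcal E(\mathcal P)=\sum_{\text{blocks }Y}\ \sum_{P\in\mathcal P}\frac{|Y\cap P|^2}{|P|}.$$
If $w$ is deficient for no part, then each part $P$ satisfies
$$\varepsilon q\,|N(w)\cap P|\le\rho(w,P)\le|P|+n^{0.9}\le2|P| .$$
The blocks owned by such a $w$ contribute at most $2d(w)/(\varepsilon q)\le2/\varepsilon$. By Lemma 4 there are $O(n^{0.6})$ other vertices, and each contributes at most $q^2k^K/n=O(1)$. Hence $\mathcal E(\mathcal P)\le3n/\varepsilon$.

A splitting raises the contribution of a block $Y$ by
$$\sum_P\sum_{P'\subset P}\frac{\big(|Y\cap P'|-|Y\cap P|/k\big)^2}{|P'|}\ \ge\ \frac{\operatorname{disc}(Y)^2}{n},$$
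by Cauchy–Schwarz. So an admissible partition that is not regular has a splitting that raises the energy by at least $\delta^6q^2=2\delta^6n$.

If no admissible partition were regular, we could start from $\{V\}$ and do this $K$ times. The energy would reach $2n/\delta>3n/\varepsilon$, a contradiction. ∎

**Lemma 6.** *Fix a vertex $u$ and an epoch $i$ that has begun. There is a set $Z$ of at most $\delta^2n$ vertices with the following property. Suppose that $w\notin Z$ and that $(u,w)$ was $\mathcal P_i$-atypical at some moment up to now. Then that moment was after the start of epoch $i$, and $d(w)$ grew by more than $2\delta q$ between the two times.*

*Proof.* Order $V$ by the time at which vertices left $F(u)$, putting $u$ first and the vertices still in $F(u)$ last. Split each part of $\mathcal P_i$ into $k$ equal pieces that are consecutive in this order.

Let $F$ be the value of $F(u)$ at any moment up to now. Then $F\cap P$ is a final segment of $P$. It is therefore covered by $j$ pieces, for some $j$ with $j/k\le|F\cap P|/|P|+\delta$. It follows that every set $Y$ satisfies
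$$\operatorname{ex}_{\mathcal P_i}(Y,F)\le\delta|Y|+\operatorname{disc}(Y). \tag{2}$$

Call a block *old* if it was complete at the start of epoch $i$. Let $Z$ be the set of owners of old blocks $Y$ with $\operatorname{disc}(Y)>\delta^2q=\delta|Y|$. Regularity applies to every splitting, so $|Z|\le\delta^2n$.

Let $w\notin Z$. Consider a moment at which $d(w)$ is at most its value at the start of epoch $i$ plus $2\delta q$. Then $N(w)$ is a disjoint union of old blocks and at most $3\delta q$ other vertices. By (2) and subadditivity,
$$\operatorname{ex}_{\mathcal P_i}(N(w),F(u))\le2\delta\, d(w)+3\delta q\le5\delta q .$$
So $(u,w)$ is not atypical at that moment. ∎

**Lemma 7.** *If $u$ is put on $L(v)$ and $uv$ is still free at a later moment, then $d(v)$ grew by less than $\delta q$ in between.*

*Proof.* Consider the global trap $D=D_{B_i,\mathcal P_i}$ at the start of epoch $i$. Each vertex of $B_i$ has more than $\delta q$ flagged neighbours, so $D$ has been hit at least $|B_i|\delta q/2$ times. By Lemma 6, $|D^*|\le|B_i|\delta^2n$. Lemma 3 gives
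$$|B_i|\frac{\delta q}2\le|B_i|\frac{\delta^2q}{\varepsilon}+2n\log_2n .$$
Thus $|B_i|=O(\sqrt n\log n)$.

There are $O(n^{0.1})$ epochs. By Lemma 4, each vertex has at most $k$ snapshots, and each adds $O(n^{0.6})$ vertices to its list. So all lists have size at most $n^{0.7}$.

While $u\in L(v)$ and $uv$ remains free, Step 4 claims $\varepsilon q$ edges from $v$ to $L(v)$ in every completed round in which Maker plays at $v$. Hence $d(v)$ grows by at most $n^{0.7}/(\varepsilon q)+1<\delta q$. ∎

We can now prove the two main estimates. They hold for all vertices, without exceptions.

**Proposition 8.** *Suppose that at some time between rounds the edge $uv$ was free, with $F(v)=F$ and $d(v)=d$. Then now*
$$\rho(u,F)\le\tfrac12(q-d+3\delta q)^2 .$$

*Proof.* Let $j=\max\{0,\lfloor d/(\delta q)\rfloor-1\}$ and $S=S_j(v)$. Then $F\subseteq S$ and $j\delta q\ge d-2\delta q$.

The vertex $u$ was not deficient for $S$ when that snapshot was taken. This is clear for $j=0$. For $j\ge1$ it follows from Lemma 7, because $d(v)$ then grew by at least $\delta q$ while $uv$ stayed free. Lemma 4 now gives
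$$\rho(u,F)\le\rho(u,S)\le|S|+2n^{0.9}\le\tfrac12(q-d+2\delta q)^2+2n^{0.9},$$
which implies the claim. ∎

Fix a vertex $u$. For $w\in N(u)$, let $N_w$ and $F_w$ be the values of $N(w)$ and $F(u)$ just before Maker claimed $uw$. Put
$$d_w=|N_w|,\qquad x_w=|N_w\cap F_w| .$$
Thus $x_w$ is the number of threats at $u$ created by the move $uw$. Trivially $x_w\le d_w$. The next estimate improves this by a quadratic term.

**Proposition 9.** *Let $W\subseteq N(u)$ and $X=\sum_{w\in W}x_w$. Then*
$$\sum_{w\in W}d_w\ \ge\ X+\frac{X^2}{q^2}-15\delta q^2 .$$

*Proof.* We first find a partition for which $u$ has few flagged neighbours. Let $i$ be the last epoch begun so far with $u\notin B_i$. It exists because $B_1=\emptyset$. Put $\mathcal P=\mathcal P_i$ and take $Z$ from Lemma 6. If epoch $i+1$ has begun, then $u$ was put on every list at its start.

Suppose $uw\in D_{u,i}^*$ and $w\notin Z$. By Lemma 6, $d(w)$ grew by more than $2\delta q$ after the start of epoch $i$ while $uw$ was free. By Lemma 7, less than $\delta q$ of this growth came after epoch $i$. So $d(w)$ grew by more than $\delta q$ during epoch $i$, which is possible for only $O(n^{0.9})$ vertices.

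Hence $|D_{u,i}^*|\le\delta^2n+O(n^{0.9})$. By Lemma 3, this trap has been hit at most $\delta q/2$ times. Since $u\notin B_i$, the number of $\mathcal P$-flagged neighbours of $u$ is at most $\delta q+1+\delta q/2\le2\delta q$. The $1$ accounts for the first move of the epoch.

Next, every unflagged neighbour $w$ satisfies
$$\operatorname{ex}_{\mathcal P}(N_w,F_w)\le6\delta q. \tag{3}$$
This is trivial if $uw$ was Maker's first move. Otherwise the excess was at most $5\delta q$ after her preceding move. Breaker then removed at most $2q$ vertices from $F(u)$, which raised the excess by at most $d_w\cdot2qk^K/n=O(1)$.

For $P\in\mathcal P$ put
$$d_{w,P}=|N_w\cap P|,\qquad x_{w,P}=|N_w\cap F_w\cap P|,\qquad f_{w,P}=|F_w\cap P|/|P| .$$
Since $f(2-f)\le1$, we have
$$x_{w,P}(2-f_{w,P})\le d_{w,P}+2\,(x_{w,P}-d_{w,P}f_{w,P})^+ .$$
Summing over $P$ and using (3) gives, for unflagged $w$,
$$d_w\ge x_w+\sum_Px_{w,P}(1-f_{w,P})-12\delta q .$$
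For flagged $w$ the same holds with $q$ in place of $12\delta q$, because $x_w\le d_w<q$. Therefore
$$\sum_{w\in W}d_w\ge X+\sum_P\sum_{w\in W}x_{w,P}(1-f_{w,P})-14\delta q^2. \tag{4}$$

Step 1 removes $N_w\cap F_w$ from $F(u)$ in the round in which $uw$ is claimed. So these sets are disjoint, and
$$1-f_{w,P}\ge\frac1{|P|}\sum_{w'\in W\text{ earlier than }w}x_{w',P}.$$
Put $X_P=\sum_{w\in W}x_{w,P}\le|P|$. Since $x_{w,P}\le q$, the double sum in (4) is at least
$$\sum_P\frac{X_P^2-qX_P}{2|P|}\ \ge\ \frac{X^2}{2n}-O(q),$$
by Cauchy–Schwarz. As $2n=q^2$, the proposition follows. ∎

## 5. The first half of a neighbourhood

Let $I(u)$ consist of the first $q/2$ neighbours of $u$, or all of them if $d(u)<q/2$. The next lemma says that any set of these moves gave Breaker many spare moves.

**Lemma 10.** *Every $W\subseteq I(u)$ satisfies $\rho(u,W)\ge\frac12|W|^2$.*

*Proof.* Suppose not. Let $J$ be the shortest initial segment of $I(u)$ that contains a counterexample $W$, and put $m=|W|/q$. Since $\rho(u,W)\ge\varepsilon q|W|$, we have
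$$2\varepsilon<m\le\tfrac12 .$$
By minimality, the lemma holds for every subset of $J$ that omits the last vertex of $J$. Since $|J|\le q/2$, this gives
$$2\rho(u,W')\ge|W'|^2-q\qquad\text{for all }W'\subseteq J. \tag{5}$$

Define a graph $\Gamma$ on $J$. For $w'$ earlier than $w$, join them if the edge $w'w$ was free just before Maker claimed $uw$. Let $\Gamma(w)$ be the neighbourhood of $w$ in $\Gamma$, and let $t_w$ be the number of its members that are earlier than $w$. Then $T(uw)=x_w+t_w$.

For $w\in W$ put
$$\alpha_w=|\Gamma(w)\cap W|/q,\qquad \beta_w=|\Gamma(w)\setminus W|/q .$$
Then $0\le\alpha_w\le m$ and $0\le\beta_w\le\frac12-m$. We write $\langle\cdot\rangle$ for the average over $w\in W$. We bound $\langle d_w\rangle$ from both sides.

*Upper bound.* Just before Maker claimed $uw$, all of $\Gamma(w)$ lay in $F(w)$. For earlier vertices this is the definition. For later ones it holds because a free edge was also free at all previous times. So Proposition 8 gives
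$$2\rho(u,\Gamma(w))\le(q-d_w+3\delta q)^2 .$$
On the other hand,
$$\rho(u,\Gamma(w))=\rho(u,\Gamma(w)\cap W)+\rho(u,\Gamma(w)\cup W)-\rho(u,W).$$
Apply (5) to the first two terms on the right, and $2\rho(u,W)<m^2q^2$ to the third. Writing $\alpha=\alpha_w$ and $\beta=\beta_w$, we get
$$\Big(1-\frac{d_w}q+3\delta\Big)^2\ge y^2-\frac2q,\qquad\text{where } y=\sqrt{\alpha^2+2m\beta+\beta^2}.$$
Now $\alpha+\beta\le y\le m+\beta\le\frac12$, so
$$y-(\alpha+\beta)\ge y^2-(\alpha+\beta)^2=2\beta(m-\alpha).$$
For large $q$ it follows that
$$\frac{d_w}q\le1-\alpha_w-\beta_w-2\beta_w(m-\alpha_w)+4\delta. \tag{6}$$

*Lower bound.* The sum $\sum_{w\in W}t_w$ counts each edge of $\Gamma$ inside $W$ once and each edge leaving $W$ at most once. Hence $\langle t_w\rangle/q\le\langle\alpha_w/2+\beta_w\rangle$.

Put $h=\langle x_w\rangle/q$. We have $\rho(uw)\ge q-x_w-t_w$ and $\langle\rho(uw)\rangle<mq/2$. Therefore
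$$h\ge\Big\langle1-\frac{m+\alpha_w}2-\beta_w\Big\rangle. \tag{7}$$
Divide the inequality of Proposition 9 by $mq^2$ and use $h^2\ge\frac32h-\frac9{16}$. This gives
$$\frac{\langle d_w\rangle}q\ \ge\ h+mh^2-\frac{15\delta}m\ \ge\ \Big(1+\frac{3m}2\Big)h-\frac{9m}{16}-\frac{15\delta}m. \tag{8}$$

*Comparison.* Combining (6), (7) and (8), we obtain
$$\langle\Phi(\alpha_w,\beta_w)\rangle\le4\delta+\frac{15\delta}m\le\frac{17\delta}m,$$
where
$$\Phi(\alpha,\beta)=\frac{\alpha-m}2+2\beta(m-\alpha)+\frac{3m}2\Big(1-\frac{m+\alpha}2-\beta\Big)-\frac{9m}{16}.$$
The function $\Phi$ is affine in $\alpha$. For $0\le\beta\le\frac12-m$, its values at the two ends of $[0,m]$ satisfy
$$\Phi(0,\beta)=m\Big(\frac7{16}+\frac\beta2-\frac{3m}4\Big)\ge\frac m{16},\qquad
\Phi(m,\beta)=m\Big(\frac32(1-m-\beta)-\frac9{16}\Big)\ge\frac{3m}{16}.$$
So $m/16\le17\delta/m$, that is, $m^2\le272\delta<4\varepsilon^2$. This contradicts $m>2\varepsilon$. ∎

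## 6. Proof of Theorem 1

Let $uv$ be an edge that is free now. By Lemma 10 and Proposition 8,
$$\tfrac12|I(u)\cap F(v)|^2\le\rho(u,F(v))\le\tfrac12\big(q-d(v)+3\delta q\big)^2 .$$
Adding the neighbours of $u$ outside $I(u)$, we get
$$|N(u)\cap F(v)|\le q-d(v)+\big(d(u)-q/2\big)^++3\delta q. \tag{9}$$
The same holds with $u$ and $v$ interchanged.

If one endpoint, say $u$, has degree at most $q/2$, add the trivial bound $|N(v)\cap F(u)|\le d(v)$ to (9). This gives $T(uv)\le(1+3\delta)q$.

If both degrees exceed $q/2$, add the two versions of (9). The degrees cancel, and we get $T(uv)\le(1+6\delta)q$.

In either case $T(uv)\le(1+\varepsilon)q$, so Maker's next move is tame. Together with Lemma 5, this shows that Breaker can follow his strategy until the board is full. Whenever Maker claims a second edge of a triangle, Breaker owns the third edge by the end of Step 1. So he wins with bias $(1+6\varepsilon)q$.

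For a general number of vertices $n$, round $\sqrt{2n}$ up to a multiple $q$ of $2k^K$. This gives
$$b_\triangle(n)\le(1+6\varepsilon)\sqrt{2n}+O_\varepsilon(1).$$
Since $\varepsilon$ can be taken arbitrarily small, this and the lower bound from (1) prove Theorem 1. ∎

**Remark.** The strategy is deterministic, but it maintains exponentially many weights. We do not know whether the constant $\sqrt2$ can be reached by a polynomial-time strategy of the kind sought in [6], or whether $b_\triangle(n)=\sqrt{2n}+O(1)$.
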